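\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\RE}{\mathrm{RE}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\lft}{\mathsf{left}}
\newcommand{\rgt}{\mathsf{right}}
\newcommand{\rng}{\mathsf{rung}}

\title{\bf Master Lists and Resettlement in the Simplex Method:\\ Random-Edge Is Exponential in the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Random-Edge pivot rule, which moves from a vertex of a linear program along a uniformly random improving edge. For programs with $d$ variables and $m$ inequalities, the best lower bound we know of is $2^{\Omega(m^{1/4})}$. It leaves open whether Random-Edge, like Kalai's rule, needs only $2^{O(\sqrt{d\log m})}$ pivots.

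We show that it can need far more. We construct programs with $m=O(d^2)$ inequalities on which Random-Edge makes $2^{\Omega(d)}=2^{\Omega(\sqrt m)}$ pivots with high probability. For large $d$ and all $m\ge d^3$, its worst case is $m^{\Theta(d)}$, which matches the trivial upper bound up to the constant in the exponent.

The construction resembles a design from matching theory, in which agents are ordered by a master list, improve through transitions, and are resettled when displaced. We realize resettlement with two extra variables per agent. They form a road on which travel towards the center is fast and travel away from it is slow.
\end{abstract}

\section{Introduction}

The simplex method solves a linear program by walking along improving edges of its feasible polytope, and a pivot rule decides which edge to take. The classical deterministic rules can be led along exponentially long paths~\cite{KM72,AZ99}. The simplest way to make a rule harder to mislead is to choose an improving edge uniformly at random. This rule is called Random-Edge.

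Randomization does help in general. For programs with $d$ variables and $m$ inequalities, Kalai~\cite{Kal92} gave a randomized rule that makes $2^{O(\sqrt{d\log m})}$ pivots in expectation. Friedmann, Hansen and Zwick~\cite{FHZ11} proved that Random-Edge is not polynomial, but their bound of $2^{\Omega(m^{1/4})}$, for programs with $m=\Theta(d)$, is well below Kalai's guarantee. This leads to our first question:
\emph{Is Random-Edge subexponential in the dimension when the number of inequalities is polynomial?}

In fixed dimension, Kalai's rule is polynomial in $m$ with an exponent that does not depend on $d$, whereas classical deterministic rules can need on the order of $m^{\lfloor d/2\rfloor}$ pivots~\cite{AZ99}. Random-Edge is linear for $d\le3$, and we know of no superlinear lower bound in any fixed dimension. This leads to our second question:
\emph{Does the exponent of Random-Edge grow with the dimension?}

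The obstacle to a lower bound is that Random-Edge has no priorities. A deterministic rule can be made to postpone a large improvement until exponentially many small ones are finished. Random-Edge takes any edge that stays improving within about $d$ pivots.

Our way around this obstacle resembles a design of Aziz, Cs\'aji, Sun and Yokoo~\cite{ACSY26} for daycare matching. They order families by a \emph{master list} and let a family displace lower-ranked ones, which are then \emph{resettled} at their initial assignments. Progress is lexicographic, but it can be slow because resettled families start over. In their hardness reduction, a family passes through a \emph{transition} assignment on the way to its preferred one, and a lock admits one transition at a time. We carry this terminology over to polytopes, without using any theorem of~\cite{ACSY26}. Every large improvement requires a long transition, only one transition is allowed to finish, and all the others are resettled at their starting points.

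Our contributions are as follows.

First, we answer the first question in the negative. With $O(d^2)$ inequalities, Random-Edge can need $2^{d/3-3}$ pivots. It is therefore exponentially slower than Kalai's rule on actual linear programs. In terms of $m$, the bound is $2^{\Omega(\sqrt m)}$.

Second, we answer the second question in the affirmative. For fixed $d$, Random-Edge can need $\Omega((m/\log m)^{\lfloor(d-3)/6\rfloor})$ pivots. For large $d$ and all $m\ge d^3$, its worst case is $m^{\Theta(d)}$.

Finally, both results come from one explicit family of nondegenerate programs with coefficients of polynomial length. Table~\ref{tab:bounds} compares the bounds. We do not obtain a bound of the form $2^{\Omega(m)}$.

\begin{table}[t]
\centering
\caption{Lower bounds on the expected number of pivots of Random-Edge.}
\label{tab:bounds}
\begin{tabular}{llll}
\toprule
Setting & Size & Lower bound & Source\\
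\midrule
Klee--Minty cubes & $m=2d$ & $\Omega(d^2)$ & \cite{BP07}\\
Abstract cubes & $m=2d$ & $2^{\Omega(\sqrt{d\log d})}$ & \cite{HZ16}\\
Linear programs & $m=\Theta(d)$ & $2^{\Omega(m^{1/4})}$ & \cite{FHZ11}\\
\midrule
Linear programs & $m=\Theta(d^2)$ & $2^{\Omega(d)}=2^{\Omega(\sqrt m)}$ & Corollary~\ref{cor:main}\\
Linear programs & $m\ge d^3$, $d$ large & $m^{\Omega(d)}$ & Corollary~\ref{cor:main}\\
Linear programs & $d$ fixed & $\Omega((m/\log m)^{\lfloor(d-3)/6\rfloor})$ & Corollary~\ref{cor:main}\\
\bottomrule
\end{tabular}
\end{table}

\section{Literature}

\paragraph{Deformed products.}
Klee and Minty~\cite{KM72} built a cube on which Dantzig's rule visits every vertex. Amenta and Ziegler~\cite{AZ99} unified this example and its successors as deformed products. The base polytope of Section~\ref{sec:counter} is a deformed product of polygons in their sense, and we claim no novelty for it. On Klee--Minty cubes themselves, Random-Edge needs only $\Theta(d^2)$ pivots in the worst case~\cite{GHZ98,BP07}.

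\paragraph{Random-Edge on linear programs.}
The closest work is that of Friedmann, Hansen and Zwick~\cite{FHZ11}. They simulate a binary counter by a Markov decision process. Each bit is delayed by a long cycle, which activity at lower bits keeps reopening. The principle that low-order activity should undo the preparation of a high-order move is theirs, and it goes back to Friedmann's work on strategy iteration~\cite{Fri09}. Their delay gadgets use one dimension per step of delay. Our gadget has arbitrary length in two dimensions, and this is what makes the bound exponential in $d$. Random-Edge in dimension three is analyzed in~\cite{KMSZ05}.

\paragraph{Abstract cubes and subexponential rules.}
Matou\v{s}ek and Szab\'o~\cite{MS06} proved a bound of $2^{\Omega(d^{1/3})}$ for acyclic unique sink orientations of cubes, which need not come from linear programs. Hansen and Zwick~\cite{HZ16} improved it to $2^{\Omega(\sqrt{d\log d})}$, showing that Random-Edge is slower than Random-Facet in that abstract setting. Subexponential upper bounds for other randomized rules are due to Kalai~\cite{Kal92} and to Matou\v{s}ek, Sharir and Welzl~\cite{MSW96}.

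\section{Model}

A linear program maximizes a linear objective over a polytope in $\mathbb R^d$ given by $m$ inequalities. It is \emph{nondegenerate} if exactly $d$ inequalities are tight at each vertex and the objective is not constant on any edge. Each vertex then has $d$ edges. An edge is \emph{improving} at a vertex if the objective increases along it.

\begin{definition}[Random-Edge]
From a given vertex, Random-Edge repeatedly moves along an improving edge chosen uniformly at random, until there is none. Each move is a \emph{pivot}. We write $\RE(d,m)$ for the largest expected number of pivots, over all nondegenerate programs with $d$ variables and at most $m$ inequalities and over all starting vertices.
\end{definition}

No vertex is visited twice, so $\RE(d,m)\le m^d$.

We use the standard \emph{lazy} form of the walk. At each vertex, label the $d$ edges bijectively by the symbols of a fixed alphabet of size $d$. At every \emph{tick}, draw an independent uniform symbol, and move along the corresponding edge if it is improving. Deleting the idle ticks gives Random-Edge.

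Throughout, $n\ge1$ is an integer, $B\ge4$ is an even integer, and
\[
r=B-1,\qquad N=2B^n,\qquad d=6n+3.
\]
All norms are maximum norms.

\section{A Counter with a Master List}
\label{sec:counter}

In this section we build a polytope with an improving path through $N$ vertices. Its levels $0,1,\dots,n$ form the master list, with level $n$ ranked highest. An improvement at one level makes all lower levels start over.

\subsection{The Base Polytope}

\paragraph{Polygons.}
Let $\sigma_i=i-B/2$ for $1\le i\le r$, so that $\sigma_r=-\sigma_1\ge1$. For $q=(q_0,\dots,q_r)$, consider the inequalities
\[
L_0:\ y\le q_0,\qquad\qquad L_i:\ \sigma_ix-y\le q_i\quad(1\le i\le r).
\]
Let \emph{point $i$} be the point at which $L_i$ and $L_{i+1}$ are tight, with indices modulo $B$. The abscissae of these points are
\[
a_0=\frac{q_0+q_1}{\sigma_1},\qquad a_i=q_{i+1}-q_i\quad(1\le i<r),\qquad a_r=\frac{q_0+q_r}{\sigma_r}.
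\]
Thus $a=A(q)$ for a linear map $A$ with $\|A(q)\|\le2\|q\|$. If $a_0<\dots<a_r$, the inequalities define a $B$-gon whose vertices are the points $0,\dots,r$. Indeed, the convex function $\max_{i\ge1}(\sigma_ix-q_i)$ then has breakpoints $a_1,\dots,a_{r-1}$, and it equals $q_0$ at $a_0$ and at $a_r$.

Call a vector $a$ \emph{antisymmetric} if $a_{r-i}=-a_i$ for all $i$. Such a vector satisfies $a=A(\tau(a))$, where
\[
\tau(a)_0=0,\qquad \tau(a)_i=\sigma_1a_0+a_1+\dots+a_{i-1}\quad(1\le i\le r).
\]
Since $r$ is odd, the vectors $\iota=(i-r/2)_i$ and $\chi=((-1)^i)_i$ are antisymmetric.

\paragraph{Levels.}
Let $\gamma=1/(2B)$. The polytope $Q$ has the variables $\bx=(x_0,x_1,y_1,\dots,x_n,y_n)$ and the objective $x_n$. Level $0$ consists of the two inequalities $-\frac12\le x_0\le\frac12$. For $1\le k\le n$, level $k$ requires $(x_k,y_k)$ to satisfy $L_0,\dots,L_r$ with
\[
q=\tau(\iota)+\gamma x_{k-1}\tau(\chi).
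\]
Write these $nB+2$ linear inequalities as $\langle\alpha_F,\bx\rangle\le\beta_F$ for $F\in\mathcal F$. For $\delta\in\mathbb R^{\mathcal F}$, let $Q(\delta)$ be obtained by replacing each $\beta_F$ with $\beta_F+\delta_F$.

\paragraph{Vertices.}
A \emph{base vertex} is a tuple $v=(i_0,\dots,i_n)$ with $i_0\in\{0,1\}$ and $i_k\in\{0,\dots,r\}$ for $k\ge1$. Let $v(\delta)$ be the point at which $x_0$ is at its lower or upper bound, according as $i_0$ is $0$ or $1$, and each $(x_k,y_k)$ is point $i_k$ of level $k$. At $v(\delta)$ we have
\begin{equation}
x_0=i_0-\tfrac12+D_0,\qquad x_k=i_k-\tfrac r2+(-1)^{i_k}\gamma x_{k-1}+D_k.
\label{eq:rec}
\end{equation}
Here $D_k$ depends only on $i_k$ and on the entries of $\delta$ at level $k$, is linear in $\delta$, and satisfies $|D_k|\le2\|\delta\|$.

Define signs by $s_n=1$ and $s_{k-1}=(-1)^{i_k}s_k$. By \eqref{eq:rec}, the objective at $v(\delta)$ is $h(v)+M_v(\delta)$, where $h(v)$ is its value at $v(0)$ and
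\begin{equation}
M_v(\delta)=\sum_{k=0}^n\gamma^{n-k}s_kD_k,\qquad |M_v(\delta)|\le3\|\delta\|.
\label{eq:M}
\end{equation}
The \emph{digit} $p_k$ of $v$ is $i_k$ if $s_k=1$. If $s_k=-1$, it is $r-i_k$ for $k\ge1$ and $1-i_0$ for $k=0$.

\begin{lemma}
\label{lem:base}
If $\|\delta\|\le1/16$, then $Q(\delta)$ is combinatorially the product of a segment and $n$ $B$-gons, and its vertices are the points $v(\delta)$. An edge that changes the index $i_k$ is improving if it increases $p_k$, and is worsening otherwise.
\end{lemma}

\begin{proof}
We have $|x_0|\le B/2$ on $Q(\delta)$. Suppose that $|x_{k-1}|\le B/2$. Then the abscissa of point $i$ of level $k$ differs from $i-r/2$ by at most $\frac14+\frac18<\frac12$. Hence the abscissae are strictly increasing, and $|x_k|\le B/2$. By induction, for every feasible choice of the lower levels, level $k$ ranges over a $B$-gon with the same incidences. This proves the first claim.

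Changing only $i_k$ leaves $x_0,\dots,x_{k-1}$ and $s_k$ unchanged. By \eqref{eq:rec}, it changes $x_n$ by $\gamma^{n-k}s_k$ times the change in $x_k$. Since $x_k$ is strictly increasing in $i_k$, the second claim follows.
\end{proof}

\subsection{The Counting Path}

Give both inequalities of level $0$ the \emph{color} $0$, and give inequality $L_i$ of level $k$ the color $(k,i\bmod2)$. There are $2n+1$ colors. Since $B$ is even, facets of the same color are disjoint, and each base vertex lies on exactly one facet of each color. The \emph{$c$-edge} at $v$ is the edge that leaves the facet of color $c$. We call $c$ \emph{pending} at $v$ if the $c$-edge is improving.

Let $v_0$ be the base vertex whose digits are all $0$. Obtain $v_{j+1}$ from $v_j$ by adding one to the lowest digit that is not maximal. If this is the digit of level $k$, then the parity of $i_k$ changes. All lower signs are therefore reversed, and all lower digits drop from their maximum to $0$. The digits of $v_j$ thus spell the number $j$, with $p_0=j\bmod2$, and the path ends at $v_{N-1}$. Let $c_j$ be the color for which $v_jv_{j+1}$ is the $c_j$-edge at $v_j$.

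\begin{lemma}
\label{lem:path}
Let $0\le j<N-1$.
\begin{enumerate}
\item[(a)] If $j$ is even, then $c_j=0$. If $j$ is odd, then $c_j=(k,p_k\bmod2)$, where $k\ge1$ is the lowest level with $p_k<r$ at $v_j$.
\item[(b)] The color $c_j$ is pending at $v_j$ but not at $v_{j+1}$. If $j$ is odd, it is not pending at $v_{j+2}$ either.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The even case is immediate, so let $j$ be odd. If $s_k=1$, the step goes from point $p_k$ to point $p_k+1$ and leaves $L_{p_k}$. If $s_k=-1$, it goes from point $r-p_k$ to point $r-p_k-1$ and leaves $L_{B-p_k}$. Both indices have the parity of $p_k$.

(b) The step is improving by Lemma~\ref{lem:base}, and the $c_j$-edge at $v_{j+1}$ leads back to $v_j$. If $j$ is odd, then $v_{j+2}$ differs from $v_{j+1}$ only in $i_0$, which does not affect the orientation of edges at levels $k\ge1$.
\end{proof}

\subsection{Signals}

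The lock will be built from quantities that measure how the objective responds to a change of the right-hand sides.

\begin{definition}[Signal]
A function $z$ on base vertices is a \emph{signal} if there are $z^0\in\mathbb R$ and $\theta\in\mathbb R^{\mathcal F}$ such that $z(v)=z^0+M_v(\theta)$ for all $v$.
\end{definition}

Signals form a linear space that contains the constants.

\begin{lemma}
\label{lem:signal}
For every color $c$ there is a signal $z_c$ such that $|z_c(v)|\ge\frac12$ for all $v$ and, for $0\le j<N-1$,
\[
z_c(v_j)>0\quad\Longleftrightarrow\quad j\text{ is even or }c=c_j.
\]
\end{lemma}

\begin{proof}
Let $\theta$ equal $\gamma^{-n}$ on both inequalities of level $0$ and vanish elsewhere. Then $M_v(\theta)=s_0(2i_0-1)=2p_0-1$, so $p_0$ is a signal.

Next, let $a$ be antisymmetric, and let $\theta$ equal $\gamma^{k-n}\tau(a)$ on level $k\ge1$ and vanish elsewhere. Then $M_v(\theta)=s_ka_{i_k}$. The choice $a=\chi$ gives the signal $(-1)^{p_k}$. The choice $a=(-1,0,\dots,0,1)$ gives a signal $e_k$ that equals $1$ if $p_k=r$, equals $-1$ if $p_k=0$, and vanishes otherwise.

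Put $z_0=1-2p_0$ and, for $\nu\in\{0,1\}$,
\[
z_{(k,\nu)}=2n(1-p_0)-\sum_{1\le l<k}(1-e_l)+\Bigl[(-1)^{p_k+\nu}-\nu e_k-\tfrac12\Bigr].
\]
The signal $z_0$ is as required. The bracket equals $\frac12$ if $p_k<r$ and $p_k\equiv\nu\pmod 2$, and it equals $-\frac12$ or $-\frac32$ otherwise. The sum is an integer between $0$ and $2(n-1)$, and it vanishes exactly when $p_1=\dots=p_{k-1}=r$. In particular, $|z_{(k,\nu)}|\ge\frac12$.

If $p_0=0$, then $z_{(k,\nu)}\ge\frac12$. If $p_0=1$, then $z_{(k,\nu)}>0$ exactly when the sum vanishes and the bracket equals $\frac12$. By Lemma~\ref{lem:path}(a), this means that $(k,\nu)=c_j$.
\end{proof}

\section{Transitions and Resettlement}

\paragraph{Overview.}
We give each color $c$ a token that travels along a road. The $c$-edge of the base polytope will be available only when the token is at an end of its road, so the trip to that end is the transition. The token heads right when $z_c>0$ and left when $z_c<0$. It travels quickly towards the center of the road and slowly away from it. A reversal of direction therefore resettles the token, erasing the effect of its earlier random progress.

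\subsection{Roads}

Let $\Lambda$ be a positive integer, fixed in Lemma~\ref{lem:regular}, and put $T=10^5\Lambda$. Let $R_0=T/2$, and let $R_c=T$ for every other color. The token of color $c$ is a point $\xi_c=(w_c,u_c)$ of the rectangle $K_c=[-T,R_c]\times[-1,1]$. Define the disjoint sets
\[
S^+=\{\tfrac12,\tfrac32,\tfrac52,\dots\}\cup\{-100,-200,-300,\dots\},\qquad S^-=-S^+,
\]
and let $S_c^\pm=(S^\pm\cap(-T,R_c))\cup\{-T,R_c\}$. Let $g_c^\pm$ be the piecewise linear function that interpolates $(w/T)^2$ at the points of $S_c^\pm$. It is convex, takes values in $[0,1]$, and has a breakpoint at every interior point of $S_c^\pm$. Put
\[
\varphi_c(w,u)=\max\{g_c^+(w)+u,\ g_c^-(w)-u\}.
\]
On $K_c$, this function takes values in $[0,2]$ and is the maximum of at most $3T$ affine functions, which we call its \emph{pieces}.

The regions of linearity of $\varphi_c$ subdivide $K_c$. The \emph{road} of $c$ is the graph of this subdivision. It has three \emph{lanes}, whose vertices we call \emph{stops}:
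\begin{center}
\begin{tabular}{lll}
\toprule
Lane & Location & Stops at\\
\midrule
upper & $u=1$ & $w\in S_c^+$\\
middle & $u=(g_c^-(w)-g_c^+(w))/2\in[-\frac12,\frac12]$ & $w\in S_c^+\cup S_c^-$\\
lower & $u=-1$ & $w\in S_c^-$\\
\bottomrule
\end{tabular}
\end{center}
Consecutive stops of a lane are joined by an edge. In addition, each stop of an outer lane is joined by a vertical \emph{rung} to the middle stop with the same $w$. The upper lane is sparse for $w<0$ and dense for $w>0$, and the lower lane is the reverse.

Two properties follow directly from this description.
\begin{enumerate}
\item[(R1)] At each point of $K_c$, the number of maximal pieces plus the number of sides of $K_c$ containing the point is at most three. Equality holds exactly at the stops. The four corners of $K_c$ have two road edges each, and all other stops have three.
\item[(R2)] The function $\ell(w,u)=w+u/4$ increases by at least $\frac18$ along every lane edge traversed to the right and along every rung traversed upwards.
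\end{enumerate}
For (R2), note that a lane edge changes $w$ by at least $\frac12$ and $u$ by at most $1$, while a rung changes $u$ by at least $\frac12$.

\subsection{Construction}

Write the signals of Lemma~\ref{lem:signal} as $z_c(v)=z_c^0+M_v(\theta_c)$. Put
\[
Z=\max_c\|\theta_c\|\ge1,\qquad \eta=\frac1{64(2n+1)ZT},\qquad \varepsilon=\frac\eta{200}.
\]
For a tuple $\xi=(\xi_c)_c$ of tokens and an inequality $F\in\mathcal F$ of color $c(F)$, define
\[
\delta_F(\xi)=\eta\sum_c\theta_{c,F}\,\ell(\xi_c)-\varepsilon\,\varphi_{c(F)}(\xi_{c(F)}).
\]
Our linear program is
\begin{equation}
\begin{aligned}
\text{maximize}\quad& x_n+\eta\sum_cz_c^0\,\ell(\xi_c)\\
\text{subject to}\quad& \xi_c\in K_c&&\text{for every color }c,\\
&\langle\alpha_F,\bx\rangle\le\beta_F+\delta_F(\xi)&&\text{for every }F\in\mathcal F.
\end{aligned}
\label{eq:lp}
\end{equation}
Each constraint in the last line stands for one linear inequality per piece of $\varphi_{c(F)}$. The program has $3(2n+1)=d$ variables and at most
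\begin{equation}
4(2n+1)+3T(nB+2)
\label{eq:size}
\end{equation}
inequalities.

\begin{lemma}
\label{lem:lp}
The program \eqref{eq:lp} is nondegenerate. Its vertices are the points $(v(\delta(\xi)),\xi)$ in which $v$ is a base vertex and every token is at a stop. Such a vertex has the following three edges for each color $c$.
\begin{enumerate}
\item[(a)] For every road edge at $\xi_c$, there is an edge that moves token $c$ along it and keeps $v$ and the other tokens fixed. It is improving exactly when it increases $z_c(v)\ell(\xi_c)$.
\item[(b)] If $\xi_c$ is a corner of $K_c$, there is an \emph{exit} edge that keeps all tokens fixed and moves $v$ along its $c$-edge. It is improving exactly when $c$ is pending at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\ell|\le2T$ and $0\le\varphi_c\le2$, we have $\|\delta(\xi)\|\le\frac1{32}+2\varepsilon\le\frac1{16}$. Thus Lemma~\ref{lem:base} applies to the slice $Q(\delta(\xi))$ for every $\xi$. In particular, the feasible region is bounded, and a feasible $\bx$ lies on at most one facet of each color of its slice.

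The tight inequalities that belong to color $c$ are the sides of $K_c$ containing $\xi_c$ and, if $\bx$ lies on a facet of color $c$, one inequality per maximal piece at $\xi_c$. By (R1), there are at most three of them. There are exactly three if and only if $\bx$ lies on a facet of color $c$ and $\xi_c$ is a stop. Hence at most $d$ inequalities are tight at any point, and exactly $d$ are tight at the listed points and nowhere else. At a listed point, the tight sides and the equalities between maximal pieces determine $\xi$, and the tight facets then determine $\bx$. So the listed points are exactly the vertices.

Along a road edge, $\varphi_c$ is affine, so $(v(\delta(\xi)),\xi)$ traces a segment on which $d-1$ inequalities remain tight. At a corner only one piece is maximal. Releasing its inequality keeps $\xi$ fixed and moves $\bx$ along the $c$-edge of the slice. By (R1), this accounts for all $d$ edges.

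The orientation of an exit edge is given by Lemma~\ref{lem:base}. For the other edges, let $\mathbf 1_c$ be the indicator vector of the inequalities of color $c$. By linearity of $M_v$, the objective at $(v(\delta(\xi)),\xi)$ equals
\[
h(v)+\eta\sum_cz_c(v)\,\ell(\xi_c)-\varepsilon\sum_cM_v(\mathbf 1_c)\,\varphi_c(\xi_c).
\]
Along a road edge, the second term changes by at least $\eta/16$ in absolute value, by Lemma~\ref{lem:signal} and (R2). By \eqref{eq:M}, the third term changes by at most $6\varepsilon<\eta/16$. Therefore the second term determines the orientation.
\end{proof}

We say that token $c$ \emph{heads right} if $z_c(v)>0$ and \emph{heads left} otherwise. By (R2), a token heading right can move rightwards and upwards, and a token heading left can move leftwards and downwards. A token \emph{fires} when its exit edge is taken. The base vertex changes only when a token fires.

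\section{The Lower Bound}

\subsection{Regular Windows}

We use the lazy walk with the symbols $(c,\lft)$, $(c,\rgt)$ and $(c,\rng)$. Lane edges are labeled by their direction, and rungs are labeled $\rng$. At a corner, the exit edge receives the missing lane direction. At an end of the middle lane, one of the two rungs receives the missing lane direction instead of $\rng$.

\begin{definition}[Regular Window]
A \emph{window} is a sequence of $\Lambda d$ consecutive ticks. It is \emph{regular} if the following conditions hold:
\begin{description}
\item[(1) balance:] every symbol is drawn between $0.99\Lambda$ and $1.01\Lambda$ times;
\item[(2) lane change:] for every color $c$, the subsequence of symbols of color $c$ contains both $(\rng\ \rgt)^{102}$ and $(\rng\ \lft)^{102}$ as contiguous blocks.
\end{description}
\end{definition}

\begin{lemma}
\label{lem:regular}
There is an absolute constant $C_0$ such that, for $\Lambda=\lceil C_0\ln N\rceil$, with probability at least $1-1/N$ every window that begins in the first $NTd$ ticks is regular.
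\end{lemma}

\begin{proof}
Fix a window. The number of occurrences of a symbol is binomial with mean $\Lambda$. By the Chernoff bound, it violates Condition~(1) with probability at most $2e^{-\Lambda/30000}$.

Fix a color, and consider the first $2\Lambda$ symbols of that color drawn from the start of the window onwards. Their types are independent and uniform, and under Condition~(1) they all lie in the window. They contain $\lfloor\Lambda/102\rfloor$ disjoint blocks of length $204$. A given pattern is therefore missed with probability at most $(1-3^{-204})^{\lfloor\Lambda/102\rfloor}$.

Hence, for $\Lambda\ge102$, a window is irregular with probability at most $3de^{-\kappa\Lambda}$, where $\kappa>0$ is an absolute constant. Since $d\le3\log_2N$ and $T=10^5\Lambda$, the union bound $NTd\cdot3de^{-\kappa\Lambda}$ is at most $1/N$ when $C_0$ is large enough.
\end{proof}

\subsection{Correctness}

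From now on we assume the event of Lemma~\ref{lem:regular}, and the argument is deterministic. We measure time in \emph{periods} of $Td$ ticks, so that a period consists of $10^5$ windows. Only the first $N$ periods will be used. The \emph{position} of token $c$ is $w_c/T$, and we write $\omega^+=\max\{\omega,0\}$.

The next lemma is the resettlement property. Up to a small error, the final position of a token does not depend on how far behind the center it started.

\begin{lemma}
\label{lem:travel}
Suppose that the base vertex does not change during an interval of $t$ periods, in which token $c$ heads right and moves from position $\omega$ to position $\omega'$.
\begin{enumerate}
\item[(a)] We have $\omega\le\omega'\le\omega^++1.01t+0.01$.
\item[(b)] If $t\ge0.1$, then $\omega'\ge\min\{R_c/T,\ \omega^++0.99t-0.02\}$.
\item[(c)] If $\omega\le R_c/T-0.01$, the token is on the upper lane from the end of the first window onwards.
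\end{enumerate}
The mirror statements hold for a token heading left, with positions negated, $R_c/T$ replaced by $1$, and the lower lane in place of the upper one.
\end{lemma}

\begin{proof}
The token moves only rightwards and upwards. Each symbol $(c,\rgt)$ advances it by one stop unless it is at the right end, and no other symbol changes $w_c$. Consecutive stops are at most $100.5$ apart, so in the first window $w_c$ increases by less than $102\Lambda<0.01T$.

Consider the block $(\rng\ \rgt)^{102}$ in the first window. After its first symbol, the token is not on the lower lane. At most $100$ middle stops lie strictly between consecutive points of $S_c^+$. Hence a token on the middle lane reaches a point of $S_c^+$ within $101$ further steps. Unless that point is the right end, the next symbol takes it up a rung. After the first window, the token is therefore on the upper lane or at the right end, and it remains so. This proves (c).

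On the upper lane, each symbol $(c,\rgt)$ increases $\max\{w_c,0\}$ by at most $1$. The rest of the interval is covered by at most $10^5t$ windows, so it contains at most $1.01tT$ such symbols. This proves (a).

The rest of the interval also contains at least $10^5t-2$ disjoint windows, and hence at least $(0.99t-0.001)T$ such symbols. If $w_c<0$, at most $T/100$ of them are needed to reach the stop $w_c=\frac12$. At a positive stop, each symbol either increases $w_c$ by $1$ or brings the token to the right end. This proves (b).

The mirror statements follow in the same way from $S^-=-S^+$.
\end{proof}

Suppose that a pending token $c$ heads right from a position $\omega>-1$, and that
\[
\Delta=R_c/T-\omega^+
\]
lies in $[0.45,0.55]$. By Lemma~\ref{lem:travel}, the token travels on the upper lane to the upper right corner. There the next symbol $(c,\rgt)$ makes it fire, and this symbol is drawn within one window. Unless another token fires first, token $c$ therefore fires after a time $t$ with
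\begin{equation}
\frac{\Delta-0.01}{1.01}\le t\le\frac{\Delta+0.02}{0.99}+0.001.
\label{eq:fire}
\end{equation}

We start the walk at the base vertex $v_0$, with every token at the stop $w=-\frac12$ of its lower lane.

\begin{lemma}
\label{lem:phases}
The first $N-1$ firings take the base vertex through $v_1,\dots,v_{N-1}$. Each of them occurs within $0.58$ periods of the previous firing, or of the start.
\end{lemma}

\begin{proof}
We maintain the following invariant for even $j$. When the base vertex becomes $v_j$, every token has its position in $[-0.6,0]$, except that for $j>0$ the token $c_{j-1}$ is at the right end of its road. The invariant holds at the start. Suppose that it holds for some even $j\le N-2$. For $j=0$, references to $c_{j-1}$ are to be ignored.

\medskip\noindent\textbf{The step from $v_j$.}
By Lemma~\ref{lem:signal}, all tokens head right. Token $0$ is pending and has $\Delta=0.5$. By \eqref{eq:fire}, it fires after a time in $[0.48,0.53]$ unless another token fires first.

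Token $c_{j-1}$ stays at the right end, and it cannot fire because it is not pending by Lemma~\ref{lem:path}(b). By Lemma~\ref{lem:travel}(a), every remaining token stays in $[-0.6,0.55]$ for $0.53$ periods, so it does not reach an end of its road. Hence token $0$ fires first, and the base vertex becomes $v_{j+1}$.

By Lemma~\ref{lem:travel}(a) and (b), every token other than $0$ and $c_{j-1}$ now has its position in $[0.45,0.55]$. If $j+1=N-1$, we are done.

\medskip\noindent\textbf{The step from $v_{j+1}$.}
By Lemma~\ref{lem:path}(b), the colors $0$ and $c_{j-1}$ are not pending at $v_{j+1}$. The pending color $c_{j+1}$ is therefore different from both, and its token has $\Delta\in[0.45,0.55]$. By Lemma~\ref{lem:signal}, this token heads right and all others head left. By \eqref{eq:fire}, it fires after a time in $[0.43,0.58]$ unless another token fires first.

All other tokens start at positive positions. By the mirror form of Lemma~\ref{lem:travel}(a), they stay at positions of at least $-0.6$ for $0.58$ periods. Only tokens $0$ and $c_{j-1}$ can be at a right end, and they are not pending. Hence token $c_{j+1}$ fires first, and the base vertex becomes $v_{j+2}$.

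At least $0.43$ periods have passed. By the mirror form of Lemma~\ref{lem:travel}(b), all other tokens now have negative positions. Token $c_{j+1}$ is at the right end of its road, so the invariant holds for $j+2$.
\end{proof}

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property. For every $n\ge1$ and every even $B\ge4$, there are a nondegenerate linear program with $6n+3$ variables and at most $Cn^2B\log B$ inequalities, and a starting vertex, from which Random-Edge makes at least $2B^n-1$ pivots with probability at least $1-1/(2B^n)$. The coefficients of the program are rationals with $O(n\log B)$ bits.
\end{theorem}

\begin{proof}
Take the program \eqref{eq:lp}, with $\Lambda$ as in Lemma~\ref{lem:regular}. It is nondegenerate by Lemma~\ref{lem:lp}. Since $T=O(n\log B)$, the bound \eqref{eq:size} is $O(n^2B\log B)$. The pieces of $\varphi_c$ have coefficients with $O(\log T)$ bits. The vectors $\theta_c$, and hence $\eta$ and $\varepsilon$, have $O(n\log B)$ bits per entry.

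With probability at least $1-1/N$, the event of Lemma~\ref{lem:regular} holds. Lemma~\ref{lem:phases} then gives $N-1$ firings within the first $N$ periods, and each firing is a pivot.
\end{proof}

\begin{corollary}
\label{cor:main}
There are absolute constants $C_1,c_1>0$ such that, for all $d\ge9$ and $m\ge C_1d^2$,
\[
\RE(d,m)\ \ge\ \max\Bigl\{4,\ \frac{c_1m}{d^2\log m}\Bigr\}^{\lfloor(d-3)/6\rfloor}.
\]
In particular:
\begin{enumerate}
\item[(i)] $\RE(d,\lceil C_1d^2\rceil)\ge2^{d/3-3}$;
\item[(ii)] for fixed $d\ge9$, $\RE(d,m)=\Omega\bigl((m/\log m)^{\lfloor(d-3)/6\rfloor}\bigr)$; and
\item[(iii)] $\RE(d,m)=m^{\Theta(d)}$, uniformly over $d\ge9$ and $m\ge\max\{C_1d^2,d^3\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $n=\lfloor(d-3)/6\rfloor$, and let $B$ be the largest even integer with $Cn^2B\log B+10\le m$. For suitable constants, $B\ge4$ and $B\ge c_1m/(d^2\log m)$.

Take the program of Theorem~\ref{thm:main} and add $d-6n-3\le5$ variables. Each of them ranges over $[0,1]$, has objective coefficient $1$, and starts at $1$. This adds at most ten inequalities and no improving edge. The expected number of pivots is at least $(1-1/N)(N-1)\ge B^n$.

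Item (i) follows from $n\ge(d-8)/6$, and item (ii) is immediate. For item (iii), we have $m/d^2\ge m^{1/3}$, so the maximum is at least a fixed positive power of $m$. Moreover, $n\ge d/15$, and the upper bound is $\RE(d,m)\le m^d$.
\end{proof}

\section{Conclusion}

We showed that Random-Edge can need exponentially many pivots in the dimension with only quadratically many inequalities, and $m^{\Theta(d)}$ pivots with at least cubically many. It therefore has no guarantee of the kind known for Kalai's rule, and its exponent in fixed dimension grows linearly with the dimension. The proof makes a random walk respect a master list: each large improvement waits behind a transition, and all transitions but one are resettled.

Several questions remain. Each of our roads needs $\Theta(\log N)$ stops to survive $N$ steps of the counter, which limits the bound to $2^{\Omega(\sqrt m)}$. It is open whether Random-Edge can need $2^{\Omega(d)}$ pivots with $m=O(d)$ inequalities. Our bound in fixed dimension is superlinear from $d=15$ onwards, and we do not know the smallest dimension in which this happens. Finally, we have not optimized constants, and the true exponent in fixed dimension lies between roughly $d/6$ and $d/2$.

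\begin{thebibliography}{99}

\bibitem{AZ99}
N.~Amenta and G.~M. Ziegler.
Deformed products and maximal shadows of polytopes.
In \emph{Advances in Discrete and Computational Geometry}, Contemporary Mathematics 223, pages 57--90, 1999.

\bibitem{ACSY26}
H.~Aziz, G.~Cs\'aji, Z.~Sun, and M.~Yokoo.
Fairness and non-wastefulness in matching with siblings and initial enrollments: Compatibility and complexity.
arXiv:2610.01041, 2026.

\bibitem{BP07}
J.~Balogh and R.~Pemantle.
The Klee--Minty random edge chain moves with linear speed.
\emph{Random Structures \& Algorithms}, 30(4), 2007.

\bibitem{Fri09}
O.~Friedmann.
An exponential lower bound for the parity game strategy improvement algorithm as we know it.
In \emph{Proceedings of LICS}, 2009.

\bibitem{FHZ11}
O.~Friedmann, T.~D. Hansen, and U.~Zwick.
Subexponential lower bounds for randomized pivoting rules for the simplex algorithm.
In \emph{Proceedings of STOC}, pages 283--292, 2011.

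\bibitem{GHZ98}
B.~G\"artner, M.~Henk, and G.~M. Ziegler.
Randomized simplex algorithms on Klee--Minty cubes.
\emph{Combinatorica}, 18(3):349--372, 1998.

\bibitem{HZ16}
T.~D. Hansen and U.~Zwick.
Random-Edge is slower than Random-Facet on abstract cubes.
In \emph{Proceedings of ICALP}, 2016.

\bibitem{KMSZ05}
V.~Kaibel, R.~Mechtel, M.~Sharir, and G.~M. Ziegler.
The simplex algorithm in dimension three.
\emph{SIAM Journal on Computing}, 34(2):475--497, 2005.

\bibitem{Kal92}
G.~Kalai.
A subexponential randomized simplex algorithm.
In \emph{Proceedings of STOC}, pages 475--482, 1992.

\bibitem{KM72}
V.~Klee and G.~J. Minty.
How good is the simplex algorithm?
In \emph{Inequalities III}, pages 159--175. Academic Press, 1972.

\bibitem{MSW96}
J.~Matou\v{s}ek, M.~Sharir, and E.~Welzl.
A subexponential bound for linear programming.
\emph{Algorithmica}, 16:498--516, 1996.

\bibitem{MS06}
J.~Matou\v{s}ek and T.~Szab\'o.
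Random Edge can be exponential on abstract cubes.
\emph{Advances in Mathematics}, 204(1):262--277, 2006.

\end{thebibliography}

\end{document}
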